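\documentclass{amsart}
\usepackage{amssymb,amsmath,amsthm}
\theoremstyle{plain}
\newtheorem{proposition}{Proposition}[section]
\newtheorem{theorem}[proposition]{Theorem}
\newtheorem{corollary}[proposition]{Corollary}
\newtheorem{lemma}[proposition]{Lemma}
\newtheorem{example}[proposition]{Example}
\newtheorem*{maintheorem*}{Main Theorem}
\newtheorem*{theorem*}{Theorem}
\newtheorem*{corollary*}{Corollary}
\newcommand{\K}{\mathbb{K}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\Hom}{\mathrm{Hom}}
\newcommand{\Sh}{\mathrm{Sh}}
\newcommand{\Loc}{\mathrm{Loc}}
\newcommand{\Aut}{\mathrm{Aut}}
\newcommand{\ms}{\mathrm{SS}}
\newcommand{\ep}{\varepsilon}

\begin{document}

\title[The chord conjecture for connected sums]{Higher twistings and the Arnol'd chord conjecture for cotangent bundles of connected sums}
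\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $N$ be the connected sum of any closed manifold of dimension at least $5$ with $S^a\times S^b$, where $a,b\geq 2$. We prove that every closed Legendrian in $ST^*N$ has a Reeb chord, for every contact form. No filling, grading or orientation is assumed. The same holds for connected sums of simply connected manifolds, with explicit exceptions described by mod $2$ cohomology, and for manifolds containing suitably intersecting spheres. The proof combines a nilpotence theorem for sheaves twisted by a fibration with a residue theorem on spheres.
\end{abstract}
\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section*{Motivation and outline of the paper}

The Arnol'd chord conjecture asks for a Reeb trajectory which starts and ends on a given closed Legendrian. One way to find it is to twist the coefficients of a Floer theory until the theory vanishes, while keeping the twisting trivial along the Legendrian. Ritter \cite[Sec.11]{Ritter} did this using the TQFT on twisted symplectic cohomology. For cotangent bundles his theorem gives a chord of $\partial L$ when $N$ is closed and simply connected, $L\subset DT^*N$ is an exact Lagrangian with Legendrian boundary, and $H^2(N)\to H^2(L)$ is not injective. Our aim is to remove both hypotheses on the Legendrian, the filling and the condition on $H^2$, for a large class of manifolds $N$.

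The conjecture holds for all Legendrians in dimension three by Hutchings--Taubes \cite{HT}, in boundaries of subcritical Stein domains by Mohnke \cite{Mohnke}, and whenever the untwisted symplectic cohomology of a Liouville filling vanishes by Zhou \cite{Zhou}. In $ST^*N$ it holds for conormals by Bro\'ci\'c--Cant--Shelukhin \cite{BCS}, and for aspherical Legendrians over orientable, rationally inessential $N$ by Zhou \cite{Zhou}.

For \emph{all} Legendrians in $ST^*N$, the closest results are those of Guo--Zhou \cite{GZ}, for $T^3$, $S^1\times S^2$ and $S^3$, and of Bro\'ci\'c--Cant \cite{BC}, for any $N$ admitting a submersion from a product of spheres. See also Shelukhin \cite{Shelukhin} for an approach through orderability. The bases in \cite{GZ,BC} have virtually abelian fundamental group, and the argument in \cite{BC} needs special relations in string topology. Our bases can have any finitely presented fundamental group, and they include simply connected manifolds whose loop space homology grows exponentially.

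We work with microlocal sheaves. \textbf{Section \ref{Section sheaves}} states the results we quote, chiefly Guillermou's doubling. Dragging one copy of the double along the Reeb flow is a sheaf version of Mohnke's construction \cite{Mohnke}.

In \textbf{Section \ref{Section twisted}} we twist by an arbitrary fibration over $N$. Vanishing by twisting in degree two is due to Ritter \cite{Ritter}; see also Albers--Frauenfelder--Oancea \cite{AFO}, and \cite{BDHO} for Floer theory with DG coefficients. We prove a bound on nilpotence, which still gives information when the twisted theory does not vanish.

\textbf{Section \ref{Section sheaf X}} attaches a sheaf to a chordless Legendrian. This is a case of a full faithfulness statement sketched by Hu--Shende--Wang \cite[App.B]{HSW}, and we include a proof. In \textbf{Section \ref{Section residues}} we restrict that sheaf to spheres. The linear algebra there is inspired by Tate's definition of residues \cite{Tate}. \textbf{Section \ref{Section chord}} deduces the Main Theorem, using classical homotopy theory collected in the Appendix (\textbf{Section \ref{Appendix}}).

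\textbf{Conventions.} Homology is taken over $\K=\Z/2$, so there are no signs. Local systems are derived: their stalks are chain complexes. We write $\Lambda\subset ST^*N$ for a non-empty closed connected Legendrian, $f:\Lambda\to N$ for the projection, and $n=\dim N$. We call $\Lambda$ \emph{chordless} if it has no Reeb chord for some contact form defining the standard contact structure.

\section{Introduction}

\subsection{The chord conjecture for cotangent bundles}

\begin{maintheorem*}
Let $N$ be a closed connected manifold of dimension $n\geq 5$. Every closed Legendrian in $ST^*N$ has a Reeb chord, for every contact form, in each of the following cases.
\begin{enumerate}
\item $N=N_0\#(S^a\times S^b)$, where $a,b\geq 2$ and $N_0$ is arbitrary.
\item $N=N_0\#N_1\#N_2$, where $N_0$ is arbitrary, $N_1,N_2$ are simply connected, the algebra $H^*(N_1)$ is not generated by one element, and $N_2$ is not a mod $2$ homology sphere.
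\item For some $2\leq a\leq b$ with $a+b=n$, the mod $2$ intersection pairing of $\pi_a(N)$ with $\pi_b(N)$ has rank greater than $n$, or it is non-zero and $b\geq a+2$.
\end{enumerate}
\end{maintheorem*}

\begin{corollary*}
The chord conjecture holds for all closed Legendrians in $ST^*N$ when $N$ is
\begin{enumerate}
\item a closed simply connected $5$-manifold with $b_2\geq 2$;
\item a closed simply connected $6$-manifold with $b_3\neq 0$;
\item a smooth hypersurface of sufficiently high degree in a given complex projective manifold of complex dimension at least $4$.
\end{enumerate}
Here $b_i$ denotes the rational Betti number.
\end{corollary*}

\subsection{Two constraints on chordless Legendrians}

The proof plays off two statements, both valid for every closed $N$. The first limits how much of the homotopy of $N$ a chordless Legendrian can avoid. Here is its simplest form; the general one is Theorem \ref{Theorem nilpotence}.

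\begin{theorem*}
Let $\Lambda$ be chordless, and let $h:N\to B$ be a map to a simply connected infinite loop space with $h\circ f$ null-homotopic. Then any product of $n+1$ elements of the augmentation ideal of $H_*(\Omega^2N)$ vanishes in $H_*(\Omega^2B)$.
\end{theorem*}

For $B=\mathbb{C}P^\infty$ this recovers Ritter's existence result (Example \ref{Example Ritter}). The second statement says that a chordless Legendrian avoids every sphere homologically. Theorem \ref{Theorem spheres} gives it with local coefficients.

\begin{theorem*}
Let $\Lambda$ be chordless and let $S^a\to N$ be an immersion with $2\leq a<n$. Then the Poincar\'e dual of $[S^a]$ vanishes in $H^{n-a}(\Lambda)$.
\end{theorem*}

\subsection{What is not proved}

The statement one would most like is the chord conjecture in $ST^*N$ for \emph{every} closed $N$, and we do not prove it. The two constraints conflict only when spheres in $N$ intersect essentially, so they do not settle the case of aspherical $N$. We also do not estimate the number of chords.

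\section{Sheaves along a Legendrian}\label{Section sheaves}

\subsection{Notation}

Let $R=\K[e^{\pm1}]$ with $e$ of degree one. Then $R[1]\cong R$, and an $R$-module is determined by the vector space $H^0$. Let $\Sh(N)$ be the $\infty$-category of sheaves of $R$-modules, and let $\Loc$ denote local systems of $R$-modules. Write $\ms(\cF)\subset ST^*N$ for the microsupport at infinity, and $\Sh_\Lambda(N)$ for the sheaves with $\ms(\cF)\subset\Lambda$.

Let $\phi_t$ be the Reeb flow and $\Lambda_t=\phi_t(\Lambda)$. If there are no chords, the $\Lambda_t$ are pairwise disjoint. Since the contact form is arbitrary, we may move $\Lambda$ by a contact isotopy. So we assume that $\Lambda$ is real analytic and in general position. In particular $f$ is finite, and near a generic point the front $f(\Lambda)$ is a single embedded hypersurface.

\subsection{Quoted results}

The following are proved in \cite{KS,GKS,Guillermou,NS,Kuo,KL}. The last two references allow coefficients such as $R$.

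\textbf{(S1) Isotopies} \cite{GKS,Kuo}. A contact isotopy $\Phi_t$ acts on $\Sh(N)$ by equivalences, given by kernels, which move microsupports by $\Phi_t$. If $\Phi_t$ is non-negative there is a natural \emph{continuation map} $\tau:\cF\to\Phi_t\cF$. It is compatible with concatenation and with homotopies through non-negative isotopies. For the geodesic flow $\sigma_t$ and small $r>0$,
$$\sigma_{-r}\cF=p_{1*}\big(p_2^*\cF|_{\{\mathrm{dist}\leq r\}}\big),$$
and $\tau:\sigma_{-r}\cF\to\cF$ is restriction to the diagonal.

\textbf{(S2) Invariance} \cite[Sec.3]{Kuo}. If $\Phi_t$ is non-negative and $\ms(\cF)$ is disjoint from $\Phi_t(\ms(\cG))$ for $0\leq t\leq T$, then continuation induces isomorphisms
$$\Hom(\cF,\cG)\cong\Hom(\cF,\Phi_T\cG),\qquad \Hom(\Phi_T\cG,\cF)\cong\Hom(\cG,\cF).$$
For a Reeb flow, the first isomorphism only needs disjointness for $0<t\leq T$.

\textbf{(S3) Wrapping} \cite[Thm.1.2]{Kuo}. The left adjoint $\mathfrak{W}$ of $\Sh_\Lambda(N)\subset\Sh(N)$ is the colimit over non-negative isotopies compactly supported in the complement of $\Lambda$. Taking the empty Legendrian, $\varinjlim\sigma_t\cF$ is locally constant.

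\textbf{(S4) Microlocalization} \cite[Part 10]{Guillermou}, \cite{Jin}. A sheaf whose microsupport near $\Lambda$ lies in $\Lambda$ defines an object $m\cF$ of the Kashiwara--Schapira stack, whose morphism sheaves are $\mu hom$. Over $\K$ this stack consists of local systems twisted by the Maslov class. Since $R[1]\cong R$, over $R$ we may regard $m\cF$ as an object of $\Loc(\Lambda)$. The functor $m$ kills local systems $V$ on $N$, and $m(\cF\otimes V)=m\cF\otimes f^*V$.

\textbf{(S5) Doubling} \cite[Part 11]{Guillermou}, \cite[Sec.7]{NS}, \cite[Sec.4]{KL}. For small $\ep>0$ there is a functor $\cD^+:\Loc(\Lambda)\to\Sh(N)$, glued from functors defined over small open subsets of $N$. Locally $\cD^+(\ell)$ is the fibre of $\tau:\cF\to\phi_\ep\cF$, where $m\cF=\ell$. Put $\cD^-(\ell)=\phi_{-\ep}\cD^+(\ell)[1]$. Then
$$\ms(\cD^\pm(\ell))\subset\Lambda\cup\Lambda_{\pm\ep},\qquad m\cD^\pm(\ell)=\ell.$$
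Shrinking $\ep$ deforms $\cD^+(\ell)$ to zero, non-characteristically for any $\cG$ whose microsupport misses $\Lambda_t$ for $0\leq t\leq\ep$. So there are no non-zero morphisms, in either direction, between $\cD^+(\ell)$ and such a $\cG$.

\textbf{(S6) Sato triangles} \cite[Sec.4]{KL}. For sheaves with Legendrian microsupports having no short chords between them, and small $\delta>0$, there is an exact triangle
$$\Hom(\cF,\phi_{-\delta}\cG)\to\Hom(\cF,\cG)\to\Gamma(ST^*N;\mu hom(\cF,\cG)).$$
For a constructible sheaf $\cE$ with perfect stalks on a manifold $U$, there is an exact triangle
$$\cE^\vee\otimes\cE\to\mathcal{H}om(\cE,\cE)\to\pi_*\mu hom(\cE,\cE),$$
where $\cE^\vee=\mathcal{H}om(\cE,R)$ and $\pi:ST^*U\to U$ is the projection.

\subsection{Doubles of a chordless Legendrian}

\begin{lemma}\label{Lemma doubles}
Let $\Lambda$ be chordless.
\begin{enumerate}
\item If $\ms(\cG)\subset\Lambda\cup\Lambda_{-\ep}$, then $m:\Hom(\cD^+(\ell),\cG)\cong\Hom(\ell,m\cG)$.
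\item If $\ms(\cG)\subset\Lambda$, then $m:\Hom(\cG,\cD^-(\ell))\cong\Hom(m\cG,\ell)$.
\item For every $T$ there are non-negative isotopies $\Psi_t$, supported away from $\Lambda$, with $\Psi_t(\Lambda_\ep)=\Lambda_{\ep+t}$ for $0\leq t\leq T$. Such isotopies are cofinal in \emph{(S3)}.
\end{enumerate}
\end{lemma}
\begin{proof}
For (1) and (2), the first term of the first triangle in (S6) vanishes by (S5).

For (3), use a contact Hamiltonian $0\leq\chi\leq1$ which vanishes near $\Lambda$ and equals $1$ near $\bigcup_{0\leq t\leq T}\Lambda_{\ep+t}$. Given a Hamiltonian supported in a compact set $C$ disjoint from $\Lambda$, choose $T$ larger than its maximum and require also $\chi=1$ on $C$. Then $T\chi$ dominates it.
\end{proof}

\section{Twisted theory}\label{Section twisted}

\subsection{Twisting by a fibration}

Let $E\to N$ be a fibration with fibres $E_x$. Over a contractible open set $U\subset N$, an \emph{$E$-twisted sheaf} is a local system on $E|_U$ with values in $\Sh(U)$. Equivalently, it is a sheaf on $U$ with values in $\Loc(E_x)$. Twisted sheaves on $N$ are obtained by gluing. The locally constant ones are the local systems on $E$, and the microlocalization of a twisted sheaf is a local system on $f^*E$.

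\emph{Technical Remark. We use \emph{(S1)}, \emph{(S2)}, the last sentence of \emph{(S3)}, and the functors $m,\cD^+$ for twisted sheaves. Over a small ball, any functor between categories of sheaves can be applied to a local system of sheaves on $E_x$ point by point. This is compatible with gluing because the functors are local on $N$: for $m$ and $\cD^+$ by construction, and for an isotopy because it is a composite of short ones, whose kernels are supported near the diagonal. The sheaf $\mathcal{H}om$ of two twisted sheaves is locally a limit over $E_x$ of untwisted ones. So it obeys the same microsupport estimate, which is what proves \emph{(S2)}. Finally, continuation is invertible on $\varinjlim\sigma_t\cF$, and this forces local constancy by a local argument.}

Let $\Aut(E_x)$ be the space of homotopy self-equivalences of $E_x$, based at the identity. Let $\cZ_E$ be the local system on $N$ with stalks $C_*(\Omega\Aut(E_x))$. A loop in $\Aut(E_x)$ acts naturally on every local system on $E_x$. So each $w\in H^*(N;\cZ_E)$ defines a natural endomorphism of every twisted sheaf.

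\noindent\textbf{Definition.} The class $w$ is \emph{monodromic} if its value at a point $x$ comes from the augmentation ideal of $H_*(\Omega^2N)$ under the monodromy map $\Omega^2N\to\Omega\Aut(E_x)$.

By parallel transport, this condition does not depend on $x$.

\subsection{The nilpotence theorem}

Suppose $f$ lifts to $\widetilde f:\Lambda\to E$. Evaluation at a point of $\widetilde f(\Lambda)$ gives a ring map $\mathrm{ev}:H^*(N;\cZ_E)\to H_*(\Omega E_x)$.

\begin{theorem}\label{Theorem nilpotence}
If $\Lambda$ is chordless and lifts to $E$, then $\mathrm{ev}(w_0\cdots w_n)=0$ for all monodromic classes $w_0,\ldots,w_n$.
\end{theorem}
\begin{proof}
\textbf{Step 1.} \emph{Let $w$ be monodromic and $x\in N$. There are a ball $U'\ni x$ and $s'>0$ such that $w\tau:\sigma_{-s'}\cF\to\cF$ vanishes on $U'$ for every twisted sheaf $\cF$.}

Take concentric balls $U'\Subset U$ around $x$ of diameter less than $r$, with $r$ as in (S1). For $X\in\Loc(E_x)$ let $X_U$ be the constant twisted sheaf on $U$, extended by zero. Let $z$ be an element of the augmentation ideal of $H_*(\Omega^2N)$ giving the value of $w$ at $x$.

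First twist by the fibration of paths starting at $x$. Let $\delta\in\Loc(\Omega N)$ be the free local system at the constant loop. It is compact, with endomorphisms $C_*(\Omega^2N;R)$. The colimit $\varinjlim\sigma_s\delta_U$ is a local system on the contractible path space, so its restriction to $\Omega N$ is constant. Hence any map from $\delta$ to this restriction kills $z$. Sections over the compact set $\overline{U'}$ commute with filtered colimits. Therefore, for large $s$ and $X=\delta$, the composite
\begin{equation}\label{Equation null}
X_{U'}\to X_U\xrightarrow{\ z\ }X_U\xrightarrow{\ \tau\ }\sigma_sX_U
\end{equation}
is zero.

Now let $X\in\Loc(E_x)$ be arbitrary. Tensor with $X$ and take the direct image (left Kan extension) along the transport map $\{\textrm{paths}\}\times E_x\to E$. This functor from path-twisted to $E$-twisted sheaves is built from tensor products and colimits, so it commutes with $\sigma_s$ and $\tau$. It sends $\delta$ to $X$ and $z$ to $w$. So \eqref{Equation null} vanishes for every $X$, with the same $s$.

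Take $X=\Gamma(U;\sigma_{-s}\cF)$. By (S1), on $U'$ the map $\sigma_{-r-s}\cF\to\sigma_{-s}\cF$ factors through $X_{U'}$. The composite $X_U\to\sigma_{-s}\cF\to\cF$ factors through $\tau:X_U\to\sigma_sX_U$. Since $w$ is natural, Step 1 follows from \eqref{Equation null} with $s'=r+s$.

\textbf{Step 2.} \emph{There is $C>0$ such that $w_0\cdots w_n\,\tau:\cF\to\phi_C\cF$ vanishes for every twisted sheaf $\cF$.}

If a morphism $p$ vanishes on an open set $O$ and $p'$ vanishes on $O'$, then $p'p$ vanishes on $O\cup O'$. Indeed, on $O\cup O'$ the map $p$ factors through a sheaf supported on the complement of $O$. Maps out of that sheaf are determined by their restrictions to $O'$.

Cover $N$ by $n+1$ open sets, each a finite disjoint union of sets small enough for Step 1. Use $w_i\tau$ on the $i$-th open set, and compose. Then $w_0\cdots w_n\tau:\cF\to\sigma_{s''}\cF$ vanishes for large $s''$. For large $C$ the Hamiltonian of $\phi_C$ dominates that of $\sigma_{s''}$, so continuation to $\phi_C\cF$ factors through $\sigma_{s''}\cF$.

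\textbf{Step 3.} Let $\ell$ be the direct image of $R_\Lambda$ under the section $\Lambda\to f^*E$. On a fibre, $\ell$ is the free local system, with endomorphisms $C_*(\Omega E_x;R)$. Put $\cF=\Psi_T\cD^+(\ell)$ with $T>C$, using Lemma \ref{Lemma doubles}(3). Then $m\cF=\ell$ and $\ms(\cF)\subset\Lambda\cup\Lambda_{\ep+T}$.

This microsupport is disjoint from its image under $\phi_t$ for $0<t\leq C$. So by (S2) and Step 2, $w_0\cdots w_n$ acts by zero on $\cF$. It therefore acts by zero on $\ell$, which is the claim.
\end{proof}

\begin{corollary}\label{Corollary principal}
Let $\Lambda$ be chordless, $B$ a simply connected infinite loop space, and $h:N\to B$ a map with $h\circ f$ null-homotopic. Then any product of $n+1$ elements of the augmentation ideal of $H_*(\Omega^2N)$ vanishes in $H_*(\Omega^2B)$.
\end{corollary}
\begin{proof}
Let $E\to N$ be the homotopy fibre of $h$, so that $f$ lifts. The group $\Omega B$ acts fibrewise on $E$, giving a map $H_*(\Omega^2B)\to H^*(N;\cZ_E)$. As $\Omega B$ is homotopy commutative, the monodromy is homotopic to this action composed with $\Omega h$. So the classes in question are monodromic.
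\end{proof}

\begin{example}\label{Example Ritter}
Take $B=\mathbb{C}P^\infty$, so that $H_*(\Omega^2B)=\K[q^{\pm1}]$. For $d\neq0$ the element $q^d-1$ is not nilpotent. So $\Lambda$ has a chord if some class in $H^2(N;\Z)$ vanishes on $\Lambda$ but not on $\pi_2(N)$. This is Ritter's criterion without the filling; compare the discussion in \cite{BC}.
\end{example}

\section{The sheaf of a chordless Legendrian}\label{Section sheaf X}

From now on sheaves are untwisted.

\begin{proposition}\label{Proposition X}
If $\Lambda$ is chordless, there is $\cX\in\Sh_\Lambda(N)$ with $m\cX=R_\Lambda$ such that
$$m:\Hom(\cX,\cG)\to\Hom(R_\Lambda,m\cG)$$
is an isomorphism for every $\cG\in\Sh_\Lambda(N)$.
\end{proposition}
\begin{proof}
Let $\cD=\cD^+(R_\Lambda)$ and $\cX=\mathfrak{W}\cD$. Let $\Psi_t$ be as in Lemma \ref{Lemma doubles}(3), so that $\ms(\Psi_t\cD)\subset\Lambda\cup\Lambda_{\ep+t}$. For any $\ell\in\Loc(\Lambda)$, (S2) gives
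$$\Hom(\Psi_t\cD,\cD^-(\ell))\cong\Hom(\Psi_t\cD,\phi_{\ep/2}\cD^-(\ell)),$$
and it also shows that the right side does not depend on $t$. Taking the limit over the cofinal family, we get an isomorphism
$$\Hom(\cX,\cD^-(\ell))\to\Hom(\cD,\cD^-(\ell)).$$
By Lemma \ref{Lemma doubles}(1),(2) this is the map $\Hom(m\cX,\ell)\to\Hom(m\cD,\ell)$. As $\ell$ is arbitrary, $R_\Lambda=m\cD\to m\cX$ is an isomorphism. Finally, $\Hom(\cX,\cG)=\Hom(\cD,\cG)=\Hom(R_\Lambda,m\cG)$ by (S3) and Lemma \ref{Lemma doubles}(1).
\end{proof}

\emph{Remark. The stalks of $\cX$ need not be finite-dimensional. This is why the next Section needs endomorphisms to be nilpotent.}

\section{Residues on spheres}\label{Section residues}

\subsection{Nilpotent endomorphisms have no trace on the cone}

\begin{lemma}\label{Lemma trace}
Let $\Sigma$ be a sphere of positive dimension. Let $W',W$ be $R$-modules with nilpotent endomorphisms $\psi',\psi$. Let $\Phi:W'_\Sigma\to W_\Sigma$ be a morphism of constant sheaves whose cone $\cE$ has perfect stalks. Let $\psi_\cE$ be the endomorphism of $\cE$ induced by a homotopy $\Phi\psi'\simeq\psi\Phi$. Then $\mathrm{tr}(\psi_\cE)=0$ in $H^*(\Sigma;R)$.
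\end{lemma}
\begin{proof}
We first show that the trace does not depend on the homotopy. Changing the homotopy changes $\psi_\cE$ by a composite
$$\cE\xrightarrow{\ \partial\ }W'_\Sigma[1]\xrightarrow{\ k\ }W_\Sigma\xrightarrow{\ q\ }\cE,\qquad\textrm{where }\partial q=0.$$
Since $\cE$ is a finite rank local system on a finite complex, $\partial=i\partial_0$ factors through a finite-dimensional summand $i:W_0\subset W'$. As $i$ is split, $\partial_0q=0$. So $\mathrm{tr}(qki\partial_0)=\mathrm{tr}(\partial_0qki)=0$.

Regard $W',W$ as vector spaces, and let $v$ be the fundamental cohomology class of $\Sigma$. Then $\Phi=\Phi_0\otimes1+\Phi_1\otimes v$ for linear maps $\Phi_0,\Phi_1:W'\to W$, both of which intertwine $\psi'$ and $\psi$. Represent $1,v$ by chain maps from $R_\Sigma$ to an injective resolution $\mathcal{I}$. Then $\Phi:W'\otimes R_\Sigma\to W\otimes\mathcal{I}$ intertwines $\psi',\psi$ strictly, and we use the zero homotopy.

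The subspaces $\ker\psi'^j$ and $\ker\psi^j$ give a finite filtration of the cone. The map $\Phi_0$ is an isomorphism modulo finite-dimensional spaces, because $\cE$ has perfect stalks. So the same is true of $\Phi_0$ on these kernels and on their successive quotients. Hence the graded pieces of the cone are finite rank local systems. On them $\psi_\cE$ is zero, so its trace vanishes by additivity.
\end{proof}

\subsection{The residue theorem}

Let $g:S^a\to N$ be an immersion transverse to $f$, with $2\leq a<n$. Then $\Lambda_g=\Lambda\times_NS^a$ is a closed $(a-1)$-manifold. Let $\nu\to N$ be an immersed tubular neighbourhood of $g$. For open $U\subset\nu$ write $\Lambda_U=\Lambda\times_NU$.

\begin{proposition}\label{Proposition residue}
Let $\cX\in\Sh_\Lambda(N)$ have $m\cX=R_\Lambda$. Let $\psi$ be a nilpotent endomorphism of $\cX|_\nu$ whose microlocalization is a class $\gamma\in H^{a-1}(\Lambda_\nu)$. Then $\langle\gamma,[\Lambda_g]\rangle=0$.
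\end{proposition}
\begin{proof}
Write $S^a=D_+\cup_\Sigma D_-$, where $D_+$ is a small closed disc missing the front. Choose a ball $U\Subset\nu$ containing $D_-$, with generic analytic boundary. Put $W'=\Gamma(U;\cX)$, and let $\cE$ be the cone of $W'_U\to\cX|_U$. Then $m\cE=R_{\Lambda_U}$, and $\psi$ induces an endomorphism $\psi_\cE$ with microlocalization $\gamma$.

The stalks of $\cE$ are perfect. To see this, shrink $U$ through a generic family of balls to a small ball around a given point. By the microlocal Morse lemma \cite[Sec.5.4, 7.5]{KS}, the sections of $\cX$ change finitely many times, each time by a microstalk.

On $D_+$ the sheaf $\cX$ is constant, say with stalk $W$. So $\cE|_\Sigma$ is the cone of a map $W'_\Sigma\to W_\Sigma$, and $\psi$ is nilpotent on $W'$ and $W$. Lemma \ref{Lemma trace} gives
\begin{equation}\label{Equation trace zero}
\mathrm{tr}(\psi_\cE|_\Sigma)=0.
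\end{equation}

We now compute this trace microlocally. The second triangle in (S6), followed by evaluation, gives a morphism
$$\rho:f_*R_{\Lambda_U}\to\cE^\vee\otimes\cE[1]\to R_U[1].$$
By Verdier duality, $\rho$ is multiplication by a class $c\in\bigoplus_iH^i(\Lambda_U)$ followed by the Gysin map $f_!$.

The component of $c$ in $H^0$ is $1$. It suffices to check this near a generic point, where the front is $\{x_1=0\}$. There $\cE$ is the sum of a constant sheaf and one of $R_{\{x_1\geq0\}}$, $R_{\{x_1<0\}}$. The triangle for the non-constant summand is
$$R_{\{x_1>0\}}\to R_{\{x_1\geq0\}}\to R_{\{x_1=0\}}$$
or its mirror image, so $\rho$ is the Thom class of the front.

Restrict the Sato triangle to the pair $(D_-,\Sigma)$. Its third term vanishes on $\Sigma$, so $\psi_\cE|_\Sigma$ is a class in $H^*(\Sigma;\cE^\vee\otimes\cE)$. Since $\psi_\cE$ extends over $D_-$, the coboundary of this class in $H^{*+1}(D_-,\Sigma;\cE^\vee\otimes\cE)$ is the image of $\gamma$ under the connecting map. Evaluating and integrating,
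$$\langle\mathrm{tr}(\psi_\cE|_\Sigma),[\Sigma]\rangle=\langle f_!(c\gamma),[D_-,\Sigma]\rangle=\langle c\gamma,[\Lambda_g]\rangle=\langle\gamma,[\Lambda_g]\rangle.$$
The last equality holds because $\gamma$ has top degree on $\Lambda_g$. Now apply \eqref{Equation trace zero}.
\end{proof}

\subsection{Chordless Legendrians avoid spheres}

Let $(B,y_0)$ be a simply connected finite complex and $h:N\to B$ a map. Let $\cP$ be the local system on $B$ whose stalk at $y$ consists of the chains on the space of paths from $y_0$ to $y$. We use the same symbol for its pull-backs. Let $F$ be the homotopy fibre of $h\circ f$, so that $H_*(\Lambda;\cP)=H_*(F)$.

Suppose a null-homotopy of $h\circ g$ is given. It defines a section $1\in H^0(S^a;\cP)$ and a lift $\Lambda_g\to F$. Poincar\'e duality on $\Lambda$ identifies
$$f^*g_!1\in H^{n-a}(\Lambda;\cP)\qquad\textrm{with}\qquad[\Lambda_g]\in H_{a-1}(F).$$

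\begin{theorem}\label{Theorem spheres}
If $\Lambda$ is chordless, then $f^*g_!1=0$ in $H^{n-a}(\Lambda;\cP)$.
\end{theorem}
\begin{proof}
Let $\gamma\in H^{a-1}(F)$. We must show that $\langle\gamma,[\Lambda_g]\rangle=0$. By (T5) in the Appendix, $\gamma^r=0$ for some $r$.

Let $V_M$ be the truncation of $\cP$ to homological degrees $\leq M$. It has finite rank, and $H^j(\Lambda;V_M^*)=H^j(F)$ for $j\leq M$. Fix $M\geq a-1$. By Proposition \ref{Proposition X} with $\cG=\cX\otimes V_M^*$, the class $\gamma$ is the microlocalization of a unique morphism
$$\beta:\cX\otimes V_M\to\cX[a-1].$$
The section $1$ extends over $\nu$. So $\psi=\beta(\,\cdot\otimes1)$ is an endomorphism of $\cX|_\nu$, and its microlocalization is the pull-back of $\gamma$.

For large $M'$, the diagonal of the path space gives a map $V_{M'}\to V_M^{\otimes r}$ sending $1$ to $1^{\otimes r}$. Compose it with the $r$-fold iterate of $\beta$. The resulting morphism $\cX\otimes V_{M'}\to\cX[r(a-1)]$ has microlocalization $\gamma^r=0$, so it vanishes by Proposition \ref{Proposition X}. Its value on $1$ is $\psi^r$. Thus $\psi$ is nilpotent, and Proposition \ref{Proposition residue} applies.
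\end{proof}

The class $g_!1$ is a homotopy invariant, so transversality can always be arranged by perturbing $g$.

\section{Arnol'd chord conjecture}\label{Section chord}

We now prove the Main Theorem, starting with the simplest case. It suffices to treat connected Legendrians. Throughout, suppose by contradiction that $\Lambda$ is chordless. Write $QY=\Omega^\infty\Sigma^\infty Y$.

\subsection{Intersecting spheres: case (3)}

Since $2a\leq n$, the classes in $\pi_a(N)$ are represented by immersions. By Theorem \ref{Theorem spheres} with $B$ a point, their Poincar\'e duals vanish on $\Lambda$. Note that $b\geq3$.

Suppose the pairing has rank greater than $n$. Then $n+1$ of these Poincar\'e duals define a map $h:N\to K(\K^{n+1},b)$ which is onto on $\pi_b$ and null-homotopic on $\Lambda$. So a basis of $H_{b-2}(K(\K^{n+1},b-2))$ comes from $\Omega^2N$. The product of these classes is non-zero by the K\"unneth theorem. This contradicts Corollary \ref{Corollary principal}.

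Suppose instead that the pairing is non-zero and $b\geq a+2$. Then some class in $H^b(N)$ vanishes on $\Lambda$ but not on some sphere $S^b\to N$. So that sphere is non-zero in the homology of the mapping cone of $f$, which is an $n$-dimensional complex. It remains non-zero in the quotient $X$ of the cone by its $(b-1)$-skeleton.

The cells of $X$ have dimensions in $[b,n]$, and $n-2\leq2(b-2)$. By (T1), $\Sigma^\infty X\simeq\Sigma^\infty\Sigma^2Y$ for a connected complex $Y$. The resulting map $h:N\to Q\Sigma^2Y$ is null-homotopic on $\Lambda$. The sphere gives a class in $H_{b-2}(\Omega^2N)$ with non-zero image in $H_*(QY)$. By (T2) this image is not nilpotent, again contradicting Corollary \ref{Corollary principal}. \qed

\subsection{A product of spheres as a summand: case (1)}

Assume $a\leq b$, so $b\geq3$. Let $h:N\to S^b$ collapse $N_0$ and then project. This map has a section, and it has a regular fibre $g:S^a\to N$ over a point $y_0$.

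On $S^b$ there is an exact triangle $\cP\to\K\to\cP[b]$, since $H_*(\Omega S^b)=\K[u]$. Its second map lies in $H^b(S^b;\cP)=\K$, which is generated by the Gysin image of $1$ from $y_0$. That generator pulls back to $g_!1$. So by Theorem \ref{Theorem spheres}, $\cP$ has a section over $\Lambda$ with augmentation $1$.

Let $K$ be the $(n-1)$-skeleton of the Eilenberg--MacLane spectrum of $\K$. Since $\dim\Lambda=n-1$, the section lifts to the bundle of spectra with fibres $K\wedge\{\textrm{paths}\}_+$. This bundle is trivialized over the homotopy fibre $F$ of $h\circ f$. We obtain a stable map
$$\Sigma^\infty_+F\to K\wedge\Sigma^\infty_+\Omega S^b\simeq\bigvee_{i\geq0}K\wedge S^{i(b-1)},$$
using (T3). On the fibre $\Omega S^b\subset F$, it is induced by the bottom cell of $K$.

Choose $i=2^j$ with $D=i(b-1)\geq n$, and project to the $i$-th summand. By (T1), $K\wedge S^D\simeq\Sigma^\infty\Sigma Y$ for a connected complex $Y$. So we get a map $F\to Q\Sigma Y$ which is non-zero on the class $u^i$.

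By (T3), $u^i$ is the homology suspension of a class $z\in H_{D-1}(\Omega^2S^b)$. Hence $z$ has non-zero image under the ring maps
$$H_*(\Omega^2S^b)\to H_*(\Omega F)\to H_*(QY).$$
By (T2), $z$ is not nilpotent in $H_*(\Omega F)$.

Replace $h\circ f:\Lambda\to S^b$ by a fibration, and let $E\to N$ be its pull-back. It has fibre $F$, and $f$ lifts to it. Consider the local system $y\mapsto C_*(\Omega^2_yS^b)$ on $S^b$. Its Wang differential is a derivation of the commutative ring $H_*(\Omega^2S^b)$, so it kills $z^2$. Thus $z^2$ extends to a global section, which gives a class $w\in H^*(N;\cZ_E)$. This class is monodromic, because $h$ has a section. But $\mathrm{ev}(w^{n+1})=z^{2n+2}\neq0$, contradicting Theorem \ref{Theorem nilpotence}. \qed

\subsection{A bound on ranks}

Let $h:N\to B$ be a map to a simply connected space. Call $y\in H_M(\Omega B)$ \emph{initial} if it is in the image of a composite of based maps
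$$\Sigma Y\to\Omega N\to\Omega B$$
which is zero on reduced homology in degrees below $M$.

Sums of initial classes of the same degree are initial, by taking wedges. Homology classes of suspensions are primitive, so Samelson products show that commutators of initial classes are initial.

\begin{lemma}\label{Lemma rank}
Let $V$ be a local system on $B$ whose stalk has homology $H_*$ in degrees $\geq0$, with $H_0=\K\cdot1$. Suppose that $\Lambda$ is chordless and that $V$ has a section over $\Lambda$ with value $1$. Then for each $M\geq2$ the classes $y\cdot1\in H_M$, for $y$ initial, span a space of dimension at most $n$.
\end{lemma}
\begin{proof}
Truncate $V$ to degrees $\leq M$. Let $E\to N$ be the fibration whose fibre $E_x$ is the component of $1$ in $\Omega^\infty V_{h(x)}$. The section lifts $f$ to $E$. Since $B$ is simply connected, $H_M$ forms a constant local system. So $K(H_M,M)$ acts fibrewise on $E$ by translations, giving a ring map
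$$H_*(K(H_M,M-1))\to H^*(N;\cZ_E).$$
Its composite with $\mathrm{ev}$ is injective, because $E_x$ is a product of Eilenberg--MacLane spaces having $K(H_M,M)$ as a factor.

Let $\Sigma Y\to\Omega N$ exhibit $y$ as initial. Its monodromy is a based map $\Sigma Y\to\Omega^\infty\mathrm{End}(V_{h(x)})$. The homotopy class of this map is determined by the action of $\widetilde H_*(\Sigma Y)$ on $H_*$. Classes of degree below $M$ act by zero by assumption, and those of degree above $M$ act by zero for degree reasons. Classes of degree $M$ act by maps $H_0\to H_M$.

So the monodromy on $E_x$ is homotopic to a family of translations. This shows that
$$y\cdot1\in H_M=H_{M-1}(K(H_M,M-1))$$
defines a monodromic class. A product of $n+1$ linearly independent such classes would be non-zero by the K\"unneth theorem, contradicting Theorem \ref{Theorem nilpotence}.
\end{proof}

\subsection{Connected sums: case (2)}

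Let $g:S^{n-1}\to N$ be the sphere separating $N_1$ from $N_0\#N_2$. Let $h:N\to B=N_1\vee N_2$ collapse this sphere to the wedge point and collapse $N_0$. Write $A_i=H_*(\Omega N_i)$ and $A=H_*(\Omega B)$, and let $T\subset A$ be the tensor algebra in (T4).

\textbf{Step 1. A section over $\Lambda$.} Let $\cP_i$ be the local system of chains on the homotopy fibres of $N_i\to B$. There is an exact triangle
$$\cP\to\cP_1\oplus\cP_2\to\K\to\cP[1]$$
which corepresents the Mayer--Vietoris sequence of $B$. Its last map is therefore the Mayer--Vietoris coboundary of $1$, and it pulls back to $g_!1$ on $N$.

By Theorem \ref{Theorem spheres}, there are sections of $\cP_1,\cP_2$ over $\Lambda$ whose augmentations add up to $1$. As $\Lambda$ is connected, one of them has augmentation $1$. So Lemma \ref{Lemma rank} applies to one of the $\cP_i$. Its stalk homology is $A\otimes_{A_i}\K$, into which $T$ injects by (T4). Hence \emph{in each degree $M\geq2$ the initial classes lying in $T$ span a space of dimension at most $n$.}

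\textbf{Step 2. A non-zero product in $A_1$.} Let $N_1'\subset N$ be $N_1$ minus a ball, and let $J\subset A_1$ be the image of $\widetilde H_*(\Omega N_1')$. We claim that $J^2\neq0$.

The sub-Hopf algebra $\K\oplus J$ equals $A_1$ in degrees $\leq n-2$. Suppose $J^2=0$. For $t,t'\in J$, the coproduct of $tt'=0$ is $t\otimes t'+t'\otimes t$. So $\dim J\leq1$.

In the Serre spectral sequence of the path fibration of $N_1$, there is then at most one non-zero row in fibre degrees $1,\ldots,n-2$. Its differential is multiplication by a class $x\in H^*(N_1)$, and it must be onto $H^j(N_1)$ for $0<j<n$. So $H^{<n}(N_1)$ is spanned by powers of $x$. By Poincar\'e duality, $H^*(N_1)$ is generated by $x$, or by the top class if $N_1$ is a homology sphere. This contradicts the hypothesis.

\textbf{Step 3. Many initial classes.} Let $k>0$ be minimal with $H_k(N_2)\neq0$, so $2\leq k\leq n/2$. By the Hurewicz theorem modulo odd torsion, some sphere $S^k\to N_2$ is non-zero in homology. We may place it in $N$. Let $u\in A_2$ be the non-zero class of its adjoint.

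Consider the Samelson products
$$\Omega N_1'\wedge S^{k-1}\to\Omega N,\qquad \Omega N_1'\wedge(\Omega N_1'\wedge S^{k-1})\to\Omega N.$$
Both domains are suspensions. Since $u$ is primitive, in the homology of $\Omega B$ these maps give
$$t\otimes u\mapsto\mathrm{ad}_t(u),\qquad t\otimes t'\otimes u\mapsto\mathrm{ad}_{tt'}(u),$$
where $\mathrm{ad}$ is the adjoint action of the Hopf algebra $A$. By (T4), their images are the subspaces $J\otimes u$ and $J^2\otimes u$ of the generating space of $T$.

Choose non-zero elements $y,y'$ of lowest degree in these two subspaces. They are initial. They have different degrees, so they generate a free associative subalgebra of $T$. The commutators
$$[\mathrm{ad}_y^{\,i}(y'),\ \mathrm{ad}_y^{\,r-i}(y')],\qquad 0\leq i<r/2,$$
are initial and have the same degree. They are linearly independent, because the elements $\mathrm{ad}_y^{\,i}(y')$ are themselves free generators of a subalgebra. For $r>2n$ this contradicts Step 1. \qed

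\subsection{Proof of the Corollary}

The $5$-manifolds in (1) have a summand $S^2\times S^3$ by Barden \cite{Barden}. The $6$-manifolds in (2) have a summand $S^3\times S^3$ by Wall \cite{Wall}. So case (1) of the Main Theorem applies to both.

For (3), let $N\subset X$ have complex dimension $k\geq3$. By Lefschetz theory, the vanishing spheres span a subspace of $H_k(N)$ of codimension at most $\dim H_k(X)$. So the intersection form has rank at least $\dim H_k(N)-2\dim H_k(X)$ on them. This tends to infinity with the degree, and case (3) applies. \qed

\section{Appendix: results quoted from homotopy theory}\label{Appendix}

\textbf{(T1)} A finite spectrum with cells in dimensions $[r,2r]$, where $r\geq2$, is the suspension spectrum of an $(r-1)$-connected complex. This follows from the Freudenthal theorem by desuspending the attaching maps one at a time.

\textbf{(T2)} For a connected complex $Y$, the Pontryagin ring $H_*(QY)$ is a polynomial algebra \cite{CLM}.

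\textbf{(T3)} For $b\geq3$ we have $H_*(\Omega S^b)=\K[u]$ with $|u|=b-1$, and $\Sigma^\infty_+\Omega S^b\simeq\bigvee_{i\geq0}S^{i(b-1)}$ \cite{James}. Each $u^{2^j}$ is the homology suspension of a class in $H_*(\Omega^2S^b)$ \cite{CLM}.

\textbf{(T4)} Let $N_1,N_2$ be simply connected. Write $A_i=H_*(\Omega N_i)$, with augmentation ideal $I_i$, and $A=H_*(\Omega(N_1\vee N_2))$. The Samelson product embeds the tensor algebra $T=T(I_1\otimes I_2)$ in $A$. Multiplication gives bijections $T\otimes A_1\otimes A_2\to A$ and $T\otimes A_2\otimes A_1\to A$. This is the effect on homology of the splitting \cite{Gray}
$$\Omega(N_1\vee N_2)\simeq\Omega\Sigma(\Omega N_1\wedge\Omega N_2)\times\Omega N_1\times\Omega N_2.$$

\textbf{(T5)} Let $F$ be the homotopy fibre of a map $\Lambda\to B$ of finite complexes, with $B$ simply connected. Then every $\gamma\in H^*(F)$ of positive degree is nilpotent. Indeed, the Eilenberg--Moore filtration of $H^*(F)$ is exhaustive and is preserved by the Steenrod squares \cite{Rector}. Its stages are finite-dimensional, since each $\mathrm{Tor}_s^{H^*(B)}(H^*(\Lambda),\K)$ is. All the powers $\gamma^{2^j}$ lie in one stage, so they vanish for large $j$.

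\end{document}
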